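\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Higher Dimensional Expansion of Convex Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The graph of a three-dimensional polytope is planar, so it cannot be a large expander of bounded degree. Kalai conjectured a separator theorem for simple polytopes of any fixed dimension. Loiskekoski and Ziegler refuted his bound with simple $4$-polytopes on $n$ vertices whose separators have size $\Omega(n/\log n)$. This left open whether polytopes of fixed dimension and bounded degree can be expanders.

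We show that they can, and that this remains true for higher dimensional expansion. For all $k\geq1$ and $d\geq 2k+2$ we construct arbitrarily large simplicial $d$-polytopes of bounded vertex degree whose $k$-skeleta have both a uniform spectral gap and uniform $\Z_2$-coboundary expansion in every degree below $k$. For $d=2k+2$, all upper Laplacians of the boundary sphere except the middle one have a uniform gap. The polar polytopes are simple and their graphs are expanders, already in dimension four.

The proof converts any tower of coverings of expanding complexes, with a bounded number of sheets at each step, into a sequence of expanding polytopes.
\end{abstract}

\section*{Introduction}

An expander is a graph with few edges that is nevertheless hard to cut. Geometry often excludes this. By the theorem of Lipton and Tarjan \cite{LT}, a planar graph on $n$ vertices has a \emph{separator} of size $O(\sqrt n)$, that is, a vertex set whose removal leaves components with at most $2n/3$ vertices. If the degrees are bounded, its spectral gap is $O(1/n)$ \cite{ST}. Similar statements hold for meshes of well-shaped simplices in $\R^d$ \cite{MTTV}. We study whether convexity also excludes expansion, for graphs and for simplicial complexes.

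Two quantities measure the expansion of a finite complex $X$ in degree $j$:
\[
\lambda_j(X):=\min_{f\notin B^j(X;\R)}\frac{\|\delta f\|^2}{\min_g\|f-\delta g\|^2},
\qquad
\phi_j(X):=\min_{f\notin B^j(X;\Z_2)}\frac{|\delta f|}{\min_g|f-\delta g|}.
\]
Here $f$ ranges over real and over $\Z_2$-valued $j$-cochains, respectively, $\|\cdot\|$ is the $\ell_2$-norm and $|\cdot|$ is the size of the support. The \emph{spectral gap} $\lambda_j$ is the least eigenvalue of the upper Laplacian on the orthogonal complement of the coboundaries. The \emph{coboundary expansion} $\phi_j$ goes back to Linial, Meshulam and Wallach \cite{LM,MW} and to Gromov \cite{Gromov}.

For $j=0$ and bounded degrees, the Cheeger inequality makes the two notions equivalent. For $j\geq1$ the spectral gap still bounds a Cheeger constant defined by vertex partitions. This was proved by Parzanchevski, Rosenthal and Tessler \cite{PRT} for complete skeleta and by Gundert and Szedl\'ak \cite{GS} in general. It does not bound $\phi_j$ \cite{GW,SKM}, so the two properties have to be established separately.

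Complexes of bounded vertex degree with these properties have been hard to find. Spectral gaps come from Garland's method \cite{Garland}. Cosystolic expansion, in which the distance to the cocycles replaces the distance to the coboundaries, was obtained in \cite{KKL,EK}. Coboundary expanders of bounded degree were then found in dimension two \cite{CL,KOW} and recently in every dimension \cite{OpenAI}.

At the opposite end, one can ask for expanders among the most restricted complexes, the boundaries of convex polytopes of a fixed dimension. Here the case of graphs was already unresolved. Kalai \cite{Kalai91,Kalai04} conjectured that the graph of a simple $d$-polytope with $n$ vertices has a separator of size $O(n^{1-1/(d-1)})$. The strongest counterexample that we know of is the following.

\begin{theorem}[Loiskekoski and Ziegler \cite{LZ1,LZ2}]\label{thm:LZ}
There are simple $4$-polytopes with an arbitrarily large number $n$ of vertices in which every separator has size $\Omega(n/\log n)$.
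\end{theorem}

Our first result gives polytopes that expand in both senses and in as many degrees as one wishes. We write $\partial P$ for the boundary complex of $P$.

\begin{theorem}\label{thm:main}
Let $k\geq1$ and $d\geq2k+2$. There are constants $\Delta,\eps>0$ and simplicial $d$-polytopes $P$ with arbitrarily many vertices, all of degree at most $\Delta$, such that
\[
\lambda_j(\partial P)\geq\eps\quad\text{and}\quad\phi_j(\partial P)\geq\eps\qquad\text{for }0\leq j\leq k-1.
\]
Moreover, $\lambda_j(\partial P)\geq\eps$ for $d-1-k\leq j\leq d-2$.
\end{theorem}

The second result shows that no sublinear bound can replace the one in Kalai's conjecture.

\begin{theorem}\label{thm:simple}
For every $d\geq4$ there is an infinite family of simple $d$-polytopes, with a bounded number of vertices on each facet, whose graphs are expanders. In particular, all their separators have size $\Omega(n)$, where $n$ is the number of vertices.
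\end{theorem}

Both theorems come from a general construction. A \emph{tower} is a sequence $K_0\leftarrow K_1\leftarrow\cdots$ of simplicial coverings of finite complexes in which every vertex of $K_i$ has at least $2$ and at most $q$ preimages in $K_{i+1}$, for some constant $q$.

\begin{theorem}\label{thm:tower}
Let $(K_i)$ be a tower of $k$-dimensional complexes, $k\geq1$, and let $d\geq2k+2$. There are simplicial $d$-polytopes $P_N$ with $\Theta(|V(K_N)|)$ vertices and uniformly bounded vertex degrees such that $K_N$ is a subcomplex of $\partial P_N$ and the following holds.
\begin{enumerate}[label=\alph*)]
\item If $\inf_i\lambda_j(K_i)>0$ for all $0\leq j<k$, then $\inf_N\lambda_j(\partial P_N)>0$ for all these $j$.
\item If $\inf_i\phi_j(K_i)>0$ for all $0\leq j<k$, then $\inf_N\phi_j(\partial P_N)>0$ for all these $j$.
\end{enumerate}
\end{theorem}

\subsection*{Discussion of Results.}
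\begin{enumerate}
\item A $d$-polytope with many vertices can have a complete $k$-skeleton exactly when $d\geq2k+2$ \cite{Grunbaum}. Theorem~\ref{thm:main} gives a bounded-degree counterpart of such neighborly polytopes throughout this range. By Gromov's theorem \cite{Gromov,DKW}, every continuous map from the $k$-skeleton of our polytopes to $\R^k$ covers some point by a constant fraction of the $k$-faces.

\item For $k=1$ the bound $d\geq4$ is optimal, by planarity. We do not know whether $d\geq2k+2$ is necessary for $k\geq2$. For $d=2k+2$, the only spectral gap missing from Theorem~\ref{thm:main} is $\lambda_k$. In dimension four this exception cannot be avoided, see Proposition~\ref{prop:middle}.

\item Taking Schlegel diagrams, we obtain geometric triangulations of a tetrahedron whose graphs are expanders of bounded degree. Hence the shape condition in \cite{MTTV} cannot be replaced by a degree bound. To our knowledge, abstract triangulations of $S^3$ with expanding graphs of bounded degree were first found in unpublished work of Lackenby and Souto.

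\item The proof of Theorem~\ref{thm:tower} uses only elementary convexity and topology. For Theorem~\ref{thm:simple} the only further input is a tower of expander graphs. For $k\geq2$ we need coboundary expanders that form a tower. Section~\ref{sec:abstract} derives them from known results. We claim no novelty for the existence of abstract coboundary expanders, which is due to \cite{OpenAI}.
\end{enumerate}

\section{Preliminaries}

\paragraph{Simplicial Complexes.}
Faces are identified with their vertex sets. We write $V(X)$ for the vertex set of $X$ and $X[U]$ for the subcomplex induced on the vertices that lie in $U$. The \emph{star} of a face $F$ is the subcomplex generated by the faces containing $F$. The \emph{link} $\lk F$ consists of the faces of the star that are disjoint from $F$. A simplicial map is a \emph{covering} if it maps the star of each vertex isomorphically onto the star of its image. Thus all complexes of a tower have the same maximum degree.

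\paragraph{Cohomology.}
We denote by $C_*(X)$ the augmented integral chain complex, with the empty face in degree $-1$. Cochains $C^j$, the coboundary $\delta$ and the coboundaries $B^j=\delta C^{j-1}$ are obtained by dualizing, so $B^0$ consists of the constants. A complex is \emph{acyclic} if its reduced integral homology vanishes. Chain maps are always the identity in degree $-1$, and chain homotopies vanish there. The same notation, including $\lambda_j$ and $\phi_j$, is used for the cellular boundary complex of any polytope.

\paragraph{Polytopes.}
We refer to \cite{Grunbaum} for basic facts. Let $P\subset\R^d$ be a simplicial $d$-polytope, $X=\partial P$, and let $z\notin P$ be a point on none of the facet hyperplanes. Let $S$ be the subcomplex generated by the facets visible from $z$, and let $R$ be generated by the remaining facets. By the beneath--beyond theorem \cite[Section~5.2]{Grunbaum}, the polytope $\conv(P\cup\{z\})$ is simplicial, with boundary complex
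\begin{equation}\label{eq:move}
X'=R\cup\bigl(z*(R\cap S)\bigr).
\end{equation}
We call this operation a \emph{move at the edge $e$} if all visible facets contain $e$. A move has two properties.
\begin{enumerate}[label=(M\arabic*)]
\item Every face of $X$ that does not contain $e$ is a face of $X'$.
\item Every face of $X'$ that is not in $X$ has the form $F\cup\{z\}$ with $F\cup e\in X$.
\end{enumerate}
The first holds because a face is the intersection of the facets containing it. The second is immediate from \eqref{eq:move}.

For a face $F$ of positive dimension, a suitable point near its barycenter sees exactly the facets containing $F$. The result is the \emph{stellar subdivision} of $F$, which removes exactly the faces containing $F$. In particular, subdividing an edge is a move.

\section{Comparing Higher-Dimensional Expansion}\label{sec:compare}

We treat both notions of expansion at once. The \emph{weight} of a cochain is $\wt(f):=\|f\|^2$ over $\R$ and $\wt(f):=|f|$ over $\Z_2$. In either case it is a sum over faces, and $\wt(f+f')\leq2\wt(f)+2\wt(f')$. Having fixed the coefficients, we say that a family of complexes \emph{expands in degree $j$} if for every $j$-cochain $f$ there is a $(j-1)$-cochain $g$ with
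\[
\wt(f-\delta g)=O(\wt(\delta f)).
\]
This means that $\lambda_j$, respectively $\phi_j$, is bounded away from zero. Here and below, implied constants are uniform over the family under consideration.

A homomorphism between chain groups is \emph{bounded} if the absolute row and column sums of its matrix are $O(1)$. Sums and compositions of bounded maps are bounded. The transpose $\alpha^*$ of a bounded map satisfies $\wt(\alpha^*f)=O(\wt(f))$. Over $\Z_2$ this is clear, and over $\R$ it follows from the Cauchy--Schwarz inequality.

\begin{lemma}\label{lem:transfer}
Let $X'\subseteq X$, and let $\alpha\colon C_*(X')\to C_*(K)$ and $\beta\colon C_*(K)\to C_*(X)$ be bounded chain maps. Suppose that bounded maps $D\colon C_i(X')\to C_{i+1}(X)$, $i\leq j$, satisfy $\partial D+D\partial=\id-\beta\alpha$. If $K$ expands in degree $j$, then for every $j$-cochain $f$ on $X$ there is a $(j-1)$-cochain $g$ on $X$ with
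\[
\wt\bigl((f-\delta g)|_{X'}\bigr)=O(\wt(\delta f)).
\]
\end{lemma}
\begin{proof}
Write $\beta^*f=\delta g_0+r$ with $\wt(r)=O(\wt(\beta^*\delta f))$. On $X'$ we have
\[
f-\delta(\alpha^*g_0+D^*f)=\alpha^*r+D^*\delta f .
\]
Let $g$ be any extension of $\alpha^*g_0+D^*f$ to $X$.
\end{proof}

Bounded maps are supplied by the classical method of acyclic carriers. A \emph{small carrier} from $X$ to $Y$ assigns to each non-empty face $F$ of $X$ an acyclic subcomplex $\Phi(F)\subseteq Y$ with $O(1)$ faces. We require that $\Phi(F')\subseteq\Phi(F)$ for $F'\subseteq F$, and that each vertex of $Y$ lies in $\Phi(F)$ for only $O(1)$ faces $F$. A map is \emph{carried} by $\Phi$ if it sends each $F$ to a chain of $\Phi(F)$.

\begin{lemma}\label{lem:carrier}
Suppose that the faces of $X$ have $O(1)$ vertices. Then a small carrier from $X$ to $Y$ carries a bounded chain map, and any two bounded chain maps that it carries are joined by a bounded chain homotopy that it also carries.
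\end{lemma}
\begin{proof}
Use induction on $\dim F$. For a chain map $\alpha$, choose $\alpha(F)$ in $\Phi(F)$ with boundary $\alpha(\partial F)$. For a homotopy $D$ between $\alpha$ and $\alpha'$, choose $D(F)$ in $\Phi(F)$ with boundary $\alpha(F)-\alpha'(F)-D(\partial F)$. In each case we fill a cycle with bounded coefficients in an acyclic complex of bounded size. Up to isomorphism there are finitely many such problems, so the fillings can be chosen with bounded coefficients. The column sums are therefore bounded, and the last condition on $\Phi$ bounds the row sums.
\end{proof}

\begin{lemma}\label{lem:polar}
Let $P$ range over simplicial $d$-polytopes of bounded vertex degree, and let $P^*$ be the polar polytope. If $\partial P$ expands in degree $j$, so does $\partial P^*$. Furthermore, $\lambda_j(\partial P^*)=\lambda_{d-2-j}(\partial P)$ for $0\leq j\leq d-2$.
\end{lemma}
\begin{proof}
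The complexes $\partial P$ and $\partial P^*$ have the same barycentric subdivision $Z$. Let $X$ be either of them. Every non-empty face of $X$ is incident to $O(1)$ others. Sending a face to its subdivision, and a flag $F_0\subset\dots\subset F_r$ to the closed face $F_r$, therefore gives small carriers in both directions. By Lemma~\ref{lem:carrier} they carry bounded chain maps. Each of the two composites shares a small carrier with the identity, so it is joined to the identity by a bounded homotopy. By Lemma~\ref{lem:transfer}, $X$ expands in degree $j$ if and only if $Z$ does.

For $j\leq d-2$ the reduced cohomology of both spheres vanishes in degree $j$. Hence $\lambda_j$ is the square of the least non-zero singular value of $\delta_j$. With suitable orientations, the matrix of $\delta_j$ on $\partial P^*$ is the transpose of the matrix of $\delta_{d-2-j}$ on $\partial P$.
\end{proof}

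\section{Examples}\label{sec:examples}

Towers of expander graphs can be built by repeated $2$-lifts, an idea of Bilu and Linial \cite{BL}. By \cite{MSS}, every regular bipartite Ramanujan graph has a Ramanujan $2$-lift. Starting with $K_{3,3}$, we get a tower of cubic graphs with $\lambda_0\geq3-2\sqrt2$ and, by the Cheeger inequality, $\phi_0\geq\lambda_0/2$.

This example illustrates our construction for $d=4$. We represent each vertex $v$ of the graph by an \emph{edge} $e_v$ of the polytope, and each edge $uv$ by the tetrahedron $e_u\cup e_v$. Subdivide every $e_v$ into a path and choose two disjoint inner edges of this path, one for each lift of $v$. The tetrahedron becomes the join of two paths, so it contains a tetrahedron for each of the four pairs of chosen edges. Thus any $2$-lift is represented in the same way as the original graph.

Repeating only this step makes the degrees grow, because the link of a chosen edge retains vertices from all earlier rounds. However, that link is the boundary of a convex polygon, of which we need only three sides. We enclose the polygon in one with a bounded number of vertices that still has these three sides. The new vertices can be realized by points of $\R^4$ very close to the chosen edge. This resets the size of the link in every round and changes nothing outside the star of the edge. Lemma~\ref{lem:shield} is the general form of this operation.

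\section{The Result for Abstract Complexes}\label{sec:abstract}

In this section we assemble the input for Theorem~\ref{thm:tower} in arbitrary dimension. For $k=1$ the tower of Section~\ref{sec:examples} suffices.

\begin{proposition}\label{prop:input}
For every $k\geq1$ there is a tower of $k$-dimensional complexes $K_i$ with $\inf_i\lambda_j(K_i)>0$ and $\inf_i\phi_j(K_i)>0$ for all $0\leq j<k$.
\end{proposition}

Let $m\geq4$, let $p$ be an odd prime and put $A=\F_p[t]$. Let $G\leq\SL_m(A)$ consist of the matrices that are upper unitriangular modulo $t$. With $E_{a,b}$ denoting the matrix units, put
\[
G_0=\{1+ctE_{m,1}:c\in\F_p\},\qquad G_i=\{1+cE_{i,i+1}:c\in\F_p\}\quad(1\leq i<m).
\]
For $J\subsetneq\{0,\dots,m-1\}$, the group $G_J=\langle G_i:i\in J\rangle$ is finite, and its matrices have entries of degree at most one. The cosets $gG_J$, ordered by reverse inclusion, are the non-empty faces of an $(m-1)$-dimensional simplicial complex $Z$. In the twin building of $\SL_m(\F_p[t,t^{-1}])$, this is the complex generated by the chambers opposite to a fixed chamber. The group $G$ acts on $Z$ preserving types, with a single simplex as quotient.

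Let $\Gamma_s$ be the group of invertible $m\times m$ matrices over $A$ that are congruent to $1$ modulo $t^s$. It is a normal subgroup of $G$, and $G/\Gamma_s$ is a finite $p$-group. An element of $G$ that moves some vertex by distance at most three is conjugate in $G$ to a product of four elements of groups $G_J$. Such a product has degree at most four. So for $s\geq5$ every non-trivial element of $\Gamma_s$ moves every vertex by distance at least four. Hence $Z_s:=\Gamma_s\backslash Z$ is a finite simplicial complex, and $Z_{s+1}\to Z_s$ is a covering with $p^{m^2-1}$ sheets. The $Z_s$ are Kac--Moody--Steinberg complexes of type $\tilde A_{m-1}$ in the sense of \cite{GVB,OVB}.

We use three known results. In the first two, $p$ is sufficiently large in terms of $m$.
\begin{enumerate}[label=(F\arabic*)]
\item (Grave de Peralta and Valentiner-Branth \cite{GVB}; Oppenheim and Valentiner-Branth \cite[Theorem~1.2]{OVB}.) The weighted graphs of $Z_s$ and of its links of positive dimension have second random walk eigenvalue at most $\mu(m,p)$, where $\mu(m,p)\to0$ as $p\to\infty$. For $j\leq m-3$, every $f\in C^j(Z_s;\Z_2)$ is at Hamming distance $O(|\delta f|)$ from a cocycle, uniformly in $s$.

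\item (Abramenko \cite{Abramenko}.) The complex $Z$ is $(m-3)$-connected. This is the outcome of the filtration by codistance that proves Theorem~A there, together with the sphericity statement in Theorem~B: up to homotopy, the contractible affine building is obtained from $Z$ by attaching cells of dimension $m-1$.

\item (Church and Ellenberg \cite{CE}; Gan and Li \cite{GL}.) For $T\subseteq\{1,\dots,m\}$, let $\Gamma_s^T\leq\Gamma_s$ consist of the matrices that agree with the identity outside the $T\times T$ block. There is a number $\omega(j)$, independent of $m$, $p$ and $s$, such that $H_j(\Gamma_s;\Z)$ is generated by the images of the groups $H_j(\Gamma_s^T;\Z)$ with $|T|\leq\omega(j)$. (Their bound depends only on $j$ and on the stable range of the ring, and $A$ is a principal ideal domain.)
\end{enumerate}
The results in (F1) weight a face by the number of facets containing it. For fixed $m$ and $p$, this changes the norms only by constant factors.

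\begin{proof}[Proof of Proposition~\ref{prop:input}]
Choose $m\geq k+3$ with $m>\omega(j)$ for all $j<k$, and then choose $p$ large. Let $K_i$ be the $k$-skeleton of $Z_{i+5}$. Garland's inequality \cite{Garland,Oppenheim} bounds the normalized spectral gap of $Z_s$ in degree $j$ from below by $1-(j+1)\mu(m,p)$. This gives the claim for $\lambda_j$. By (F1), it remains to show that $\tilde H^j(Z_s;\Z_2)=0$ for $j<k$.

Put $\Lambda=\Z[1/p]$. We first show that $\SL_m(A)$ acts trivially on $H_j(\Gamma_s;\Lambda)$, by a standard argument from homological stability (compare \cite{Charney}). Fix $T$ with $|T|\leq\omega(j)$ and an index $c\notin T$. Consider $g=1+rE_{a,c}$ with $a\neq c$ and $r\in A$. If $a\notin T$, then $g$ centralizes $\Gamma_s^T$. If $a\in T$, let
\[
N=\Bigl\{1+\sum_{b\in T}r_bE_{b,c}:r_b\in t^sA\Bigr\}.
\]
Then $g$ normalizes $N\rtimes\Gamma_s^T\leq\Gamma_s$ and acts trivially on its quotient by $N$. As $N$ is an $\F_p$-vector space, the quotient map is an isomorphism on homology with coefficients in $\Lambda$. In both cases, $g$ fixes the image of $H_j(\Gamma_s^T;\Lambda)$ in $H_j(\Gamma_s;\Lambda)$ pointwise. The same holds for $1+rE_{c,a}$. These matrices generate $\SL_m(A)$, so (F3) gives the claim.

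By (F2), $H_j(Z_s;\Lambda)\cong H_j(\Gamma_s;\Lambda)$ as $G$-modules. Thus the finite $p$-group $G/\Gamma_s$ acts trivially on $H_j(Z_s;\Lambda)$. Taking its coinvariants is exact over $\Lambda$, so $H_j(Z_s;\Lambda)$ equals the homology of the quotient of $Z_s$ by this group, which is a simplex. Hence $\tilde H_j(Z_s;\Lambda)=0$ for $j<k$. Since $p$ is odd, the universal coefficient theorem finishes the proof.
\end{proof}

\section{Our Results}

\subsection{Construction of the Polytopes}

The following lemma is the geometric core of the proof. Its bound on the number of moves does not depend on the polytope.

\begin{lemma}\label{lem:shield}
Let $e$ be an edge of a simplicial $d$-polytope $P$, and let $F_1,\dots,F_r\in\partial P$, $r\geq1$, be faces containing $e$. At most $2^{r+d}$ moves at $e$ produce a polytope in which $F_1,\dots,F_r$ are still faces and every vertex of $\lk e$ either is new or belongs to some $F_i$.
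\end{lemma}
\begin{proof}
Put the origin at the midpoint of $e$, and let $\rho$ be the orthogonal projection onto $e^\perp\cong\R^{d-1}$. Linear functions on $e^\perp$ are regarded as functions on $\R^d$ by way of $\rho$. For $i\leq r$, choose such a function $\ell_i$ that is non-negative on $P$ and vanishes on $P$ exactly along $F_i$. The functions that are positive at all vertices outside $e$ form a non-empty open set. Choose $d-1$ linearly independent ones, $\ell_{r+1},\dots,\ell_{r+d-1}$. The cone
\[
Q=\{u\in e^\perp:\ell_i(u)\geq0\text{ for all }i\}
\]
is pointed, contains $\rho(P)$, and has at most $2^{r+d}$ extreme rays.

Let $W$ be the set of vertices of $P$ outside $\bigcup_iF_i$. Then $\rho(W)$ lies in the interior of $Q$. Perturbing generators of the extreme rays, we find vectors $u_1,\dots,u_n$ in the interior of $Q$, with $n\leq2^{r+d}$, such that $\rho(W)$ lies in the interior of $\cone(u_1,\dots,u_n)$. Both conditions are open.

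We treat the vectors one at a time. Let $P'$ be the current polytope. The cone over $\rho(P')$ is cut out by the inequalities of the facets containing $e$. After a further small perturbation, $u_s$ lies on none of their hyperplanes. If $u_s$ belongs to this cone, we do nothing. Otherwise we add the point $z=tu_s$ for a small $t>0$. It sees some facet containing $e$. It strictly satisfies the inequality of each facet not containing $e$, because the origin does. So this is a move at $e$. Since $\ell_i(z)>0$ for all $i$, both $e$ and the $F_i$ remain faces.

At the end, the cone over the projected polytope contains all $u_s$, so it has $\rho(W)$ in its interior. A proper face containing $e$ projects into the boundary of this cone, and therefore contains no vertex of $W$.
\end{proof}

Fix a tower $(K_i)$ and $d\geq2k+2$ as in Theorem~\ref{thm:tower}. Implied constants may depend on these data, but not on the position in the tower. We construct $P_0\subset P_1\subset\cdots$ and write $X_i=\partial P_i$. A vertex has \emph{level} $i$ if it first appears in $P_i$. Each vertex of level $i\geq1$ is assigned an \emph{owner} in $V(K_i)$.

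The complex $X_i$ comes with pairwise disjoint \emph{active edges} $e_v$, $v\in V(K_i)$. For $i\geq1$ both endpoints of $e_v$ are owned by $v$. Writing $e_\sigma=\bigcup_{v\in\sigma}e_v$, we maintain the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item For $\sigma\subseteq V(K_i)$ we have $e_\sigma\in X_i$ if and only if $\sigma\in K_i$.
\item All vertices of the star of $e_v$ in $X_i$ have level $i$. If $i\geq1$, they are owned by $v$ or by neighbors of $v$.
\item If $i\geq1$, each vertex of $K_i$ owns $O(1)$ vertices.
\end{enumerate}

\paragraph{The First Polytope.}
Number the vertices of $K_0$ as $1,2,\dots$. Take the cyclic polytope with vertices $(t,t^2,\dots,t^d)$ for sufficiently many $t=1,2,\dots$, and put $e_v=\{2v-1,2v\}$. For $\sigma\in K_0$, the polynomial $\prod_{v\in\sigma}(t-2v+1)(t-2v)$ has degree at most $d$, is non-negative on the integers and vanishes exactly on $e_\sigma$. So $e_\sigma$ is a face. As long as some $e_\sigma$ with $\sigma\notin K_0$ is a face, remove it by a stellar subdivision. The result is $P_0$.

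\paragraph{From $P_i$ to $P_{i+1}$.}
First, subdivide each active edge $e_v$ into a path with inner vertices $y_1,\dots,y_{2r}$, where $u_1,\dots,u_r$ are the preimages of $v$ in $K_{i+1}$. Put $e_{u_s}=\{y_{2s-1},y_{2s}\}$, with both endpoints owned by $u_s$. Each simplex $e_\sigma$, $\sigma\in K_i$, becomes a join of paths. Hence $e_\tau$ is now a face for every $\tau\in K_{i+1}$.

Second, go through the vertices $u$ of $K_{i+1}$ in any order. Apply Lemma~\ref{lem:shield} to the edge $e_u$ and the faces $e_\tau$ with $u\in\tau\in K_{i+1}$, and let $u$ own the new vertices. By (M1), the faces $e_\tau$ with $u\notin\tau$ survive as well. The result is $P_{i+1}$.

\paragraph{Descendants.}
A vertex of level greater than $a$ is a \emph{descendant} of $v\in V(K_a)$ if its owner lies over $v$. By construction, every move made after $X_a$ satisfies:
\begin{equation}\label{eq:star}
\parbox{0.85\textwidth}{if the new vertex is a descendant of $v\in V(K_a)$, then the move is at $e_v$ or at an edge containing a descendant of $v$.}
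\end{equation}
Let $F$ be a face of $X_a$ or of any later complex. Let $F_{\leq a}$ be the set of its vertices of level at most $a$. Let $s_a(F)$ be the set of those $v\in V(K_a)$ for which $F$ contains $e_v$ or a descendant of $v$. Then
\begin{equation}\label{eq:shadow}
F_{\leq a}\cup e_{s_a(F)}\in X_a .
\end{equation}
Indeed, for $F\in X_a$ the set in question is $F$ itself. If a move at $e$ creates the face $F\cup\{z\}$, then $F\cup e$ was a face by (M2), and $s_a(F\cup\{z\})\subseteq s_a(F\cup e)$ by \eqref{eq:star}. So \eqref{eq:shadow} follows by induction on the moves.

\paragraph{Verification of the Properties.}
Property (P3) holds for $X_{i+1}$ by Lemma~\ref{lem:shield}, with a bound that depends only on $d$ and the vertex stars of $K_0$.

Property (P2) holds for $e_u$ right after $u$ has been treated. Consider a later move in the same round, at $e_{u'}$. By (M2), it can add only its new vertex to the star of $e_u$, and only if $e_u\cup e_{u'}$ was a face. In that case $u'$ is a neighbor of $u$. So (P2) is preserved.

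For (P1), suppose that $e_\tau\in X_{i+1}$ and pick $u\in\tau$. By (P2), the other elements of $\tau$ are neighbors of $u$. By \eqref{eq:shadow} and (P1) for $X_i$, the image $s_i(e_\tau)$ of $\tau$ is a face of $K_i$. The covering is an isomorphism on the star of $u$, so $\tau\in K_{i+1}$. The converse was checked above. This completes the construction.

\medskip
For a complex $X$ of our sequence, let $X[a,b]$ be the subcomplex induced on the levels between $a$ and $b$. Let $Y_b\subseteq X_b$ consist of the faces that contain no active edge of $X_b$. Fix one endpoint $x_v$ of every edge $e_v$.

\begin{lemma}\label{lem:structure}
\begin{enumerate}[label=\alph*)]
\item The levels of adjacent vertices of $X_N$ differ by at most one, and all vertex degrees are $O(1)$.
\item For $b<N$ we have $X_N[0,b]=Y_b$. For $a\leq N$, the map $v\mapsto x_v$ embeds $K_a$ in $Y_a\subseteq X_N$.
\item For $\emptyset\neq\sigma\in K_a$, let $U_\sigma$ consist of the vertices $x_v$ and the descendants of $v$, for all $v\in\sigma$. Then $X_b[U_\sigma]$ is acyclic for every $b\geq a$.
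\end{enumerate}
\end{lemma}
\begin{proof}
a) Let $y$ have level $a+1\geq1$ and be a descendant of $v\in V(K_a)$. By \eqref{eq:shadow}, its neighbors of level at most $a$ lie in the star of $e_v$ in $X_a$. By (P2) and (P3), they have level exactly $a$ and there are $O(1)$ of them. This proves the first claim. All other neighbors thus have level $a+1$ or $a+2$. By \eqref{eq:shadow} and (P1), they are descendants of $v$ or of neighbors of $v$, so there are $O(1)$ of them too. The neighbors of a vertex of level $0$ lie in the fixed set $V(X_1)$.

b) By \eqref{eq:star}, no move after $X_b$ is at an edge of $Y_b$. So $Y_b$ survives by (M1). Conversely, the active edges of $X_b$ are removed in the next round, and no move creates a face on old vertices. The second claim follows from (P1).

c) For $b=a$ the complex is a simplex. Consider a later move from $X$ to $X'$ at an edge $e$, whose new vertex $z$ is a descendant of $v\in V(K_a)$. By \eqref{eq:star}, some endpoint $x$ of $e$ is either $x_v$ or a descendant of $v$. Thus $U=U_\sigma$ contains both or neither of $x$ and $z$. If it contains neither, then $X'[U]=X[U]$ by (M1) and (M2). If it contains both, then in the notation of \eqref{eq:move},
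\[
X[U]=R[U]\cup S[U],\qquad X'[U]=R[U]\cup\bigl(z*(R\cap S)[U]\bigr).
\]
In each union the second term is a cone, with apex $x$ and $z$ respectively, and it meets $R[U]$ in $(R\cap S)[U]$. By excision, the reduced homology of both complexes is $H_*(R[U],(R\cap S)[U])$. So acyclicity is preserved.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tower}}

By (P3), the number $n_i$ of vertices of level $i$ is $\Theta(|V(K_i)|)$. In particular,
\begin{equation}\label{eq:growth}
n_i=O(2^{i-l}n_l)\qquad\text{for }i\leq l.
\end{equation}
Together with Lemma~\ref{lem:structure}, this gives all claims of the theorem except expansion.

Fix the coefficients $\R$ or $\Z_2$, and assume that the $K_i$ expand in all degrees $0\leq j<k$. Each single $X_N$ is a sphere and has $\lambda_j,\phi_j>0$ in these degrees, so we may assume $N\geq3$. Put $X=X_N$, and write $\wt_{a,b}(f)$ for the weight of the restriction of $f$ to $X[a,b]$. The next lemma gives expansion on a few consecutive levels.

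\begin{lemma}\label{lem:band}
Let $0\leq j<k$, and let $a,b$ be integers with $0\leq b\leq N$ and $a<b\leq a+3$. For every $f\in C^j(X)$ there is $g\in C^{j-1}(X)$ with
\[
\wt_{a+1,b}(f-\delta g)=O\bigl(\wt_{a,b}(\delta f)\bigr).
\]
\end{lemma}

We postpone its proof and first deduce the theorem. The argument is a quantitative Mayer--Vietoris gluing, of the kind used for differential forms by McGowan \cite{McGowan}.

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $f\in C^j(X)$ with $0\leq j<k$. For $0\leq i\leq N$, Lemma~\ref{lem:band} gives $g_i$ with
\[
r_i:=\wt_{i-2,i}(f-\delta g_i)=O\bigl(\wt_{i-3,i}(\delta f)\bigr).
\]
Then $\sum_ir_i=O(\wt(\delta f))$, and for $1\leq i\leq N$ we have
\begin{equation}\label{eq:overlap}
\wt_{i-2,i-1}\bigl(\delta(g_i-g_{i-1})\bigr)\leq2r_i+2r_{i-1}.
\end{equation}

Suppose first that $j\geq1$. By \eqref{eq: overlap-ref} and Lemma~\ref{lem:band} in degree $j-1$, there are $c_i\in C^{j-2}(X)$ with
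\[
\wt_{i-1,i-1}(g_i-g_{i-1}-\delta c_i)=O(r_i+r_{i-1}).
\]
Replace each $g_i$ by $g_i-\delta(c_1+\dots+c_i)$. This does not change $\delta g_i$, and now $\wt_{i-1,i-1}(g_i-g_{i-1})=O(r_i+r_{i-1})$. Define $g(F)=g_i(F)$, where $i$ is the highest level of a vertex of $F$.

A $j$-face $F$ with highest level $i$ lies in $X[i-1,i]$. Moreover, $\delta g(F)-\delta g_i(F)$ is a signed sum of the values of $g_{i-1}-g_i$ on those $(j-1)$-faces of $F$ that lie in $X[i-1,i-1]$. As the degrees are bounded,
\[
\wt(f-\delta g)=O\Bigl(\sum_ir_i\Bigr)=O(\wt(\delta f)).
\]

Now let $j=0$. Each $\delta g_i$ is a constant $c_i$, and \eqref{eq:overlap} gives $n_{l-1}\wt(c_l-c_{l-1})\leq2r_l+2r_{l-1}$. We have
\[
\wt(c_N-c_i)\leq2\sum_{l=i+1}^N(3/2)^{l-i}\wt(c_l-c_{l-1}),
\]
trivially over $\Z_2$ and by Cauchy--Schwarz over $\R$. With \eqref{eq:growth} we get
\[
\sum_in_i\wt(c_N-c_i)=O\Bigl(\sum_{l=1}^Nn_{l-1}\wt(c_l-c_{l-1})\sum_{i<l}(3/4)^{l-i}\Bigr)=O\Bigl(\sum_lr_l\Bigr).
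\]
Therefore $\wt(f-c_N)\leq2\sum_ir_i+2\sum_in_i\wt(c_N-c_i)=O(\wt(\delta f))$.
\end{proof}

To prove Lemma~\ref{lem:band} we work in $X_b$, and we must then push chains off the active edges so that they survive in $X_N$. The next lemma does this. It is the second place where we need $d\geq2k+2$.

\begin{lemma}\label{lem:push}
We have $\tilde H_i(Y_b;\Z)=0$ for $i<k$. There is a bounded chain map $\kappa\colon C_i(X_b)\to C_i(Y_b)$, defined for $i\leq k$, that is the identity on the chains of $Y_b$ and sends chains of $X_b[a,b]$ to chains of $X_b[a,b]$ for every $a\leq b$.
\end{lemma}
\begin{proof}
For $\sigma\in K_b$, let $L_\sigma$ consist of the faces of $\lk e_\sigma$ that contain no active edge. Thus $L_\emptyset=Y_b$. Put $s=|\sigma|$. The link of $e_\sigma$ is a sphere of dimension $d-1-2s$, and the complement of $L_\sigma$ in it is the union of the open stars of its active edges. Every non-empty intersection of these open stars is the open star of a face, hence contractible. By (P1), their nerve is the link of $\sigma$ in $K_b$, which has dimension at most $k-s$. The nerve theorem and Alexander duality give
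\[
\tilde H_i(L_\sigma;\Z)\cong\tilde H^{d-2-2s-i}(\lk\sigma;\Z).
\]
Since $d\geq2k+2$, this group vanishes for $i\leq k-s-1$. The case $s=0$ is the first claim.

For $s\geq1$, the augmented chain complex of $L_\sigma$ is therefore exact in degrees at most $k-2s$. So there are maps $D_\sigma$, raising the degree by one, with $\partial D_\sigma+D_\sigma\partial=\id$ in these degrees. As $L_\sigma$ has $O(1)$ vertices, we can choose them bounded.

Sorting the faces by the active edges that they contain, we obtain
\[
C_*(X_b)=\bigoplus_{\sigma\in K_b}e_\sigma*C_*(L_\sigma),\qquad
\partial(e_\sigma*y)=\partial e_\sigma*y+e_\sigma*\partial y .
\]
The faces in the term $\partial e_\sigma*y$ contain fewer than $|\sigma|$ active edges. In degrees at most $k$, define $D(e_\sigma*y)=e_\sigma*D_\sigma y$ for $\sigma\neq\emptyset$, and $D=0$ on $C_*(Y_b)$. Then $\theta=\id-\partial D-D\partial$ is a bounded chain map in these degrees and is the identity on $C_*(Y_b)$. For $\sigma\neq\emptyset$,
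\[
\theta(e_\sigma*y)=-\partial e_\sigma*D_\sigma y-D(\partial e_\sigma*y),
\]
so $\theta$ lowers the number of active edges. Hence $\kappa=\theta^{k+1}$ takes values in $C_*(Y_b)$. By (P2), $D$ introduces only vertices of level $b$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:band}]
If $a<0$, then $b\leq2<N$ and $X[a+1,b]=X[a,b]=Y_b$. This is one of three fixed complexes, and its reduced cohomology in degree $j$ vanishes by Lemma~\ref{lem:push}. The claim follows.

Let $a\geq0$. Every vertex of $X[a+1,b]$ is a descendant of a unique vertex of $K_a$. By \eqref{eq:shadow} and (P1), this defines a simplicial map $\alpha\colon X[a+1,b]\to K_a$. Let $\beta\colon K_a\to Y_a$ be the embedding $v\mapsto x_v$. Since $b-a\leq3$, each vertex of $K_a$ has $O(1)$ descendants of level at most $b$. So $\alpha$ and $\beta$ induce bounded chain maps, and by Lemma~\ref{lem:structure}c),
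\[
F\mapsto X_b[U_{\alpha(F)}]
\]
is a small carrier from $X[a+1,b]$ to $X_b[a,b]$. It carries both the inclusion and $\beta\alpha$. Lemma~\ref{lem:carrier} gives a bounded homotopy $D$, with values in $C_*(X_b[a,b])$, such that $\partial D+D\partial=\id-\beta\alpha$.

If $b=N$, these values are chains of $X[a,b]$. If $b<N$, we replace $D$ by $\kappa D$ in degrees at most $k-1$. By Lemmas~\ref{lem:structure}b) and~\ref{lem:push}, the new map has values in $C_*(X[a,b])$. It satisfies the same identity, because $X[a+1,b]$ and $\beta(K_a)$ are contained in $Y_b$, where $\kappa$ is the identity. In both cases the claim follows from Lemma~\ref{lem:transfer}, applied to $X[a+1,b]\subseteq X[a,b]$ and $K=K_a$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:simple}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Theorem~\ref{thm:tower} to the tower of Proposition~\ref{prop:input}. This gives the bounds for $0\leq j\leq k-1$. By Lemma~\ref{lem:polar}, $\lambda_{d-2-j}(\partial P_N)=\lambda_j(\partial P_N^*)$ is also bounded away from zero for these $j$.
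\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Apply Theorem~\ref{thm:tower} to the tower of graphs from Section~\ref{sec:examples}. The polar polytopes $P_N^*$ are simple. Their facets have boundedly many vertices, since the vertices of $P_N$ lie in boundedly many facets. By Lemma~\ref{lem:polar}, their $d$-regular graphs have $\phi_0\geq\eps$ for some fixed $\eps>0$.

Let $S$ be a separator of such a graph with $n$ vertices. Suppose that $|S|\leq n/6$. The components of the remainder can then be split into two groups, each with at least $n/6$ vertices in total. The smaller group sends at least $\eps n/6$ edges to $S$. Hence $|S|\geq\eps n/(6d)$.
\end{proof}

\subsection{The Middle Degree}

Finally, we show that for $d=4$ the gap missing from Theorem~\ref{thm:main} cannot be obtained by any construction. Linking numbers have been used to relate expansion and torsion in $3$-manifolds by Zung \cite{Zung}.

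\begin{proposition}\label{prop:middle}
Let $X$ be a triangulation of $S^3$ with $n$ vertices, degrees at most $\Delta$ and $\lambda_0(X)\geq\eps$. Then $\lambda_1(X)=O_{\Delta,\eps}(\log\log n/\log n)$.
\end{proposition}
\begin{proof}
Let $L_0$ be the graph Laplacian of $X$, and consider the random walk with the symmetric transition matrix $W=I-L_0/(2\Delta)$. For some $t=O(\log n)$, all entries of $W^t$ are at least $1/(2n)$. Choose six independent uniform vertices. Join each pair by an independent walk of length $t$ conditioned on its endpoints. At any given time, such a walk is at any given vertex with probability at most $2/n$, and the walks for disjoint pairs are independent. Put $r=\lfloor\frac12\log_\Delta n\rfloor$. With probability $1-O(t^2/\sqrt n)$, any two walks for disjoint pairs are at distance greater than $r$. For large $n$ we may fix such a choice.

The walks define a map $K_6\to S^3$, which we perturb to an embedding. By the theorem of Conway, Gordon and Sachs \cite{CG,Sachs}, two disjoint triangles have odd linking number. Hence $X$ contains closed walks $a$ and $b$ of length at most $3t$, at distance greater than $r$, with non-zero linking number.

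Within the stars of its vertices, deform $b$ to a closed walk of length $O(t)$ in the dual graph. Its signed crossings of triangles form an integral $2$-cocycle $\beta$ with $\|\beta\|=O(t)$. Write $\beta=\delta f$ with $f\perp B^1(X;\R)$, and put $\lambda=\lambda_1(X)$. Then $\|f\|=O(t/\sqrt\lambda)$. Up to sign, $f(a)$ is the linking number, so $|f(a)|\geq1$.

Let $L=\delta^*\delta$ act on $1$-cochains, let $M=O(1)$ bound its norm, and put $T=I-L/M$. The cochain
\[
f-T^rf=\frac1M\sum_{i=0}^{r-1}T^i\delta^*\beta
\]
is supported within distance $r$ of $b$, so it vanishes on $a$. Therefore
\[
1\leq|(T^rf)(a)|\leq3t\,e^{-\lambda r/M}\|f\|=O\bigl(t^2\lambda^{-1/2}e^{-\lambda r/M}\bigr).
\]
If $\lambda\geq1/\log n$, this forces $\lambda r=O(\log\log n)$.
\end{proof}

\end{document}
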